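# The Singer conjecture in dimension four, and virtual Poincaré submersions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the first $L^2$-Betti number of a Poincaré duality group of dimension at least three is zero. Hence every closed aspherical 4-manifold satisfies the Singer conjecture, has $\chi\ge 0$, and has $\chi\ge|\sigma|$ if it is oriented. If its fundamental group is virtually RFRS, then some finite cover admits a Poincaré submersion onto the circle if and only if $\chi=0$.

## 1. Introduction

Klein [Kl] calls a map of finitely dominated Poincaré spaces a *Poincaré submersion* if its homotopy fibres are again such spaces. In analogy with the Browder–Levine fibering theorem, he shows that finiteness conditions on the fibre force a given map to be one. The underlying question is which spaces admit such a map to the circle, at least after passing to a finite cover.

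The $L^2$-Betti numbers $b_i^{(2)}$ are obstructions [Lü]. For aspherical spaces whose fundamental group is RFRS in the sense of Agol [Ag], Kielak [Ki] and Fisher–Italiano–Kielak [FIK] obtained virtual fibering from vanishing hypotheses on $L^2$-homology. The *Singer conjecture* predicts that a closed aspherical $n$-manifold has $b_i^{(2)}=0$ for $2i\ne n$, so that these obstructions reduce to the Euler characteristic. We prove this prediction in degree one.

**Theorem A.** *Let $G$ be a torsion-free one-ended group of type $FP_2$ with $H^2(G;\mathbb ZG)=0$. Then $b_1^{(2)}(G)=0$.*

**Corollary B.**

1. *If $G$ is a Poincaré duality group of dimension $n\ge3$, then $b_1^{(2)}(G)=b_{n-1}^{(2)}(G)=0$. In particular, every $PD_3$-group is $L^2$-acyclic.*
2. *Every closed aspherical topological 4-manifold $M$ satisfies the Singer conjecture. Thus $\chi(M)=b_2^{(2)}(M)\ge0$ (the Hopf–Thurston conjecture in dimension four). If $M$ is oriented, then $\chi(M)\ge|\sigma(M)|$ (the Gromov–Lück inequality).*

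**Corollary C.**

1. *A virtually RFRS $PD_n$-group with $n\ge3$ virtually maps onto $\mathbb Z$ with finitely generated kernel.*
2. *A virtually RFRS $PD_3$-group is virtually the fundamental group of a closed surface bundle over the circle.*
3. *Let $M$ be a finite aspherical Poincaré complex of dimension four with virtually RFRS fundamental group. Some finite cover of $M$ admits a Poincaré submersion onto $S^1$ if and only if $\chi(M)=0$. In that case some finite cover is homotopy equivalent to a bundle over $S^1$ whose fibre is a closed 3-manifold.*

### Previous results

The Singer conjecture was known in the following main cases (see [Lü, Chapter 11] and [KKL]):

- 3-manifolds, by Lott–Lück [LL] and geometrization;
- locally symmetric spaces, and manifolds of sufficiently pinched negative curvature;
- Kähler hyperbolic manifolds, by Gromov [Gr];
- in dimension four, right-angled Coxeter manifolds (Davis–Okun [DO]), manifolds with hierarchies (Okun–Schreve [OS]), and most complex surfaces (Albanese–Di Cerbo–Lombardi [ADL]).

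For nonpositively curved Riemannian 4-manifolds, $\chi\ge0$ is due to Milnor and Chern [Ch]. The Singer conjecture was open even for these [ADL]. Anderson's examples [An] show that negative curvature without cocompactness does not suffice.

To my knowledge, Theorem A and both corollaries are new. The conclusions of Corollary C were previously available only under vanishing hypotheses on $L^2$-Betti numbers. We prove nothing about degrees $2\le i\le n-2$ when $n\ge5$.

### Outline and sources of ideas

Suppose $b_1^{(2)}(G)>0$, so that $G$ has nontrivial functions of finite energy. By Cauchy–Schwarz, generic level sets of two such functions meet in a finite set. Since $H^2(G;\mathbb ZG)=0$, one can cut a level set along another and cap off the pieces (Lemma 2.1). On the other hand, Rips theory bounds the number of nested, coarsely disjoint cuts through an edge (Proposition 3.1).

We pass to a suitable subgroup $H$ (§6) and ask whether its cuts satisfy a linear isoperimetric inequality. If they do, the pieces of level sets converge to too many cuts (§7). If they do not, counterexamples to the inequality converge to an invariant measure on cuts, and this measure contradicts the choice of $H$ (§8).

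The route from cut points to real trees to splittings follows work on the cut point conjecture [BM, Bo, Le, Sw]. Harmonic straightening of cuts is suggested by Gromov's proof of Stallings' theorem [Ka], and Lemma 2.1 by factorization through trees [WY]. Our rigid subgroups are modelled on Peterson–Thom [PT]. Section 5 uses the counting argument of Burton–Keane [BK] and the pruning argument of Benjamini–Lyons–Schramm [BLS].

Besides standard facts about trees, random walks and von Neumann dimension, the proof of Theorem A uses two results.

**Theorem R** (Rips, Sela, Guirardel; see the corollary to the Main Theorem of [Gu]). *Let a finitely generated group act minimally on an $\mathbb R$-tree, without a global fixed point and with trivial arc stabilizers. Then the tree is a line, or the group splits over a cyclic (possibly trivial) subgroup.*

**Theorem MS** (Mihalik–Shepherd [MS, Theorem 1.1]). *Let a one-ended finitely generated group act without a global fixed point on a simplicial tree $T$, with finitely generated accessible edge stabilizers. Then it acts minimally and without a global fixed point on a simplicial tree $T'$ with the following properties.*

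- *Vertex and edge stabilizers of $T'$ are finitely generated, and lie in vertex and edge stabilizers of $T$ respectively.*
- *For a suitable finite generating set, the preimage of each half-tree under an orbit map spans a connected one-ended subgraph of the Cayley graph.*

## 2. Cuts and functions of finite energy

In §§2–8, $G$ satisfies the hypotheses of Theorem A and **we assume $b_1^{(2)}(G)>0$**. In particular $G$ is nonamenable. We will reach a contradiction.

"Nearly all" means all but finitely many. Fix a finite symmetric generating set $S\not\ni1$ and its left-invariant word metric. Since $G$ is $FP_2$, its Cayley graph is the 1-skeleton of a 2-complex $X$ with a free cocompact $G$-action and $H_1(X;\mathbb Z)=0$. Let $\delta\ge1$ bound the diameters of the 2-cells.

The group $H^2(G;\mathbb ZG)$ consists of the finitely supported 2-cochains that vanish on all 2-cycles, modulo coboundaries of finitely supported 1-cochains. So our hypotheses give:

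**(2.1)** Every integral or mod 2 one-cocycle on $X$ is a coboundary $df$. If it is finitely supported, then $f$ is constant off a finite set.

**(2.2)** If $\gamma$ is an integral 1-cochain and $d\gamma$ is finitely supported, then $d\gamma=d\beta$ for a finitely supported $\beta$.

A *cut* is a subset $A\subset G$, with *sides* $A$ and $A^c$. Its boundary $\partial A$ is the set of edges joining the two sides. When we treat a set of edges as a subset of $G$, we mean its endpoints. Two sets are *coarsely disjoint* if any bounded neighbourhoods of them have finite intersection. We write "$u\to c$ along $Y$" if, for each $\varepsilon>0$, we have $|u-c|<\varepsilon$ on nearly all of $Y$. A *ray* is an infinite path that visits each vertex finitely often.

Let $D$ be the space of functions $u:G\to\mathbb R$ with $du\in\ell^2$, with seminorm $\|du\|$. All subspaces of $D$ that we consider contain the constants. The subspace $\mathbb R+\ell^2(G)$ is closed because $G$ is nonamenable, and it is proper because $b_1^{(2)}(G)>0$.

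For each $R$ we have $\sum_{d(x,y)\le R}|u(x)-u(y)|^2\le C_R\|du\|^2$. Hence convergence of $u\in D$ along a set passes to its bounded neighbourhoods. Two sets along which $u$ has different limits are coarsely disjoint.

Fix a Lipschitz function $\psi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac13]$ and to $0$ on $[\frac23,\infty)$. The following is immediate.

**(2.3)** If $u\in D$ and $u\to1$ along $\partial B$, then $w=1_B\,\psi(u)$ lies in $D$. If $u\to0$ along $Y$, then $w=1_B$ on nearly all of $Y$.

**Lemma 2.1.** *Let $u,v_1,\dots,v_k\in D$ be bounded and let $\varepsilon>0$. For almost every $t\in\mathbb R$ there are cuts $A_1,\dots,A_n$ such that:*

1. *$1_{\{u>t\}}+\sum_i1_{A_i}$ is constant mod 2 off a finite set;*
2. *along each $\partial A_i$ we have $u\to t$, and the accumulation values of each $v_j$ lie in an interval of length $\varepsilon$.*

*Proof.* For a 2-cell $\tau$, let $J_v(\tau)$ be the smallest interval containing the values of $v$ at its vertices. By Cauchy–Schwarz,
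$$\sum_\tau|J_u(\tau)|\,|J_{v_j}(\tau)|<\infty .$$
So almost every $(t,s)$ lies in only finitely many of the rectangles $J_u(\tau)\times J_{v_j}(\tau)$. For almost every $t$, we can therefore divide the range of each $v_j$, at such points $s$, into finitely many intervals of length at most $\varepsilon$. This divides the range of $v=(v_1,\dots,v_k)$ into boxes.

Assign each edge to the box containing the value of $v$ at a chosen endpoint. Let $\gamma_i$ be the restriction of $\gamma=d1_{\{u>t\}}$ to the edges assigned to the $i$th box. On nearly every 2-cell, either $\gamma$ vanishes or all edges are assigned to the same box. Thus $d\gamma_i$ is finitely supported.

By (2.2) and (2.1), $\gamma_i$ agrees with some $df_i$ off a finite set. Take $A_i=\{f_i\text{ odd}\}$. Then (2) holds by construction, and (1) follows from (2.1). ∎

**Lemma 2.2.** *Suppose $G$ acts on a simplicial tree $T$ without a global fixed point. Then it acts minimally on a simplicial tree $T'$, again without a global fixed point, whose vertex and edge stabilizers are finitely generated and lie in those of $T$, and whose edge stabilizers are one-ended. In particular, $G$ does not split over a cyclic subgroup.*

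*Proof.* First apply Dunwoody's construction [DD, Chapter VI]. Triangulate $X$ and map it equivariantly to $T$. The components of the preimages of edge midpoints are tracks. Each separates $X$, and its stabilizer acts on it cocompactly. The dual tree has finitely generated edge stabilizers, and its stabilizers lie in those of $T$. Finitely generated torsion-free groups are accessible, by Grushko's theorem, so Theorem MS gives a tree $T'$.

For the rest of this proof, build $X$ on the generating set from Theorem MS. Let $C$ be an edge stabilizer of $T'$, and let $O\subset G$ be the preimage of one of the two half-trees at that edge. Then $\partial O$ is infinite and consists of finitely many $C$-orbits.

If $C$ has more than one end, then $\partial O=E_1\sqcup E_2$ with $E_1,E_2$ infinite and coarsely disjoint. By (2.2), the restriction of $d1_O$ to $E_1$ agrees with some $df$ off a finite set. As $O$ and $O^c$ are one-ended, $f$ is constant on nearly all of each. So $df$ cannot be nonzero on nearly all of $E_1$ and zero on nearly all of $E_2$. This is a contradiction. (For finitely presented groups this last step is in [MS].) ∎

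### Random walks

Let $\Gamma\le G$ be finitely generated and nonamenable, with a chosen finite symmetric generating set. Let $(W_n)$ be simple random walk on $\Gamma$, with law $\mathbb P_x$ when started at $x$.

**Lemma 2.3.** *Let $u\in D$.*

1. *The limit $u_\infty=\lim u(W_n)$ exists a.s. The map $u\mapsto u_\infty-u(1)$ is continuous from $D$ to $L^2(\mathbb P_1)$. If $u_\infty$ is a.s. constant, then $u|_\Gamma\in\mathbb R+\ell^2(\Gamma)$.*
2. *Suppose $u\to c$ along $\partial A$, and let $\varepsilon>0$. As $x\to\infty$ in $\Gamma\cap\{|u-c|\ge\varepsilon\}$, the probability that the walk from $x$ never changes sides of $A$ tends to $1$.*

*Proof.* Orthogonal projection gives $u|_\Gamma=h+f$, with $h$ harmonic of finite energy and $f\in\ell^2(\Gamma)$. The Green operator $\mathcal G$ is bounded on $\ell^2(\Gamma)$, so it maps $\ell^1$ boundedly into the functions that vanish at infinity. Put $q(x)=\mathbb E_x|h(W_1)-h(x)|^2$. Then $q\in\ell^1$ and
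$$\mathbb E_x\sum_nf(W_n)^2=\mathcal G(f^2)(x),\qquad \mathbb E_x\sup_n|h(W_n)-h(x)|^2\le4\,\mathcal Gq(x).$$
Martingale convergence gives (1).

The same estimates show that, as $x\to\infty$, with probability tending to $1$ the walk keeps $|u(W_n)-u(x)|<\varepsilon/2$ for all $n$. With probability tending to $1$ it also avoids any given finite set. This gives (2). ∎

A cut $A$ *splits* $\Gamma$ if, for each side of $A$, the walk eventually stays in that side with positive probability. We use the same term for left cosets of $\Gamma$. A cut is *essential* if it splits $G$.

Call $\Gamma$ *active* if some $u\in D$ has $u|_\Gamma\notin\mathbb R+\ell^2(\Gamma)$. The group $G$ is active.

**Lemma 2.4.**

1. *Suppose $u\in D$ and $u\to c$ along $\partial A$, but neither along $\Gamma\cap A$ nor along $\Gamma\setminus A$. Then $A$ splits $\Gamma$ and is essential.*
2. *Let $\Gamma$ be active and let $L'\subset D$ be a dense subspace. Then some $u\in L'$ has nonconstant $u_\infty$. If $A$ splits $\Gamma$, there is $u\in L'$ such that, for every $c$, each side of $A$ contains a ray of $\Gamma$ along which $u$ has a limit different from $c$.*

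*Proof.* Part (1) follows from Lemma 2.3(2), applied to $\Gamma$ and to $G$.

For (2), let $\mathcal E$ be a shift-invariant event of positive probability. Suppose $u_\infty$ is a.s. constant on $\mathcal E$ for every $u\in L'$. By continuity this holds for every $u\in D$, and it then holds under every $\mathbb P_x$. Lévy's zero–one law gives $\sup_x\mathbb P_x(\mathcal E)=1$. Translating, we find that for every $u\in D$ the law of $u_\infty$ under $\mathbb P_1$ has atoms of mass arbitrarily close to $1$. So $u_\infty$ is always constant, contrary to activity.

Thus the $u\in L'$ with $u_\infty$ constant on $\mathcal E$ form a proper subspace. Choose $u$ outside the two subspaces given by the sides of $A$, and take tails of sample paths as the rays. ∎

### Straightening cuts

A *half-space* is a cut whose sides are nonempty and have only infinite connected components. Its boundary is infinite. Two cuts are *nested* if a side of one is disjoint from a side of the other. Otherwise they *cross*.

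For an essential cut $A$, use the walk on $G$ to define
$$f_A(x)=\mathbb P_x(W_n\in A\text{ eventually})-\mathbb P_x(W_n\in A^c\text{ eventually}),\qquad A^*=\{f_A>0\}.$$
The function $f_A$ is harmonic, with supremum $1$ and infimum $-1$. By the maximum principle, $A^*$ is a half-space. Also $(gA)^*=gA^*$ and $f_{A^c}=-f_A$.

Call essential cuts $A,B$ *apart* if both of the following hold:

- some $u\in D$ has different limits along $\partial A$ and $\partial B$;
- nearly all of $\partial A$ lies in one side of $B$, and nearly all of $\partial B$ lies in one side of $A$.

**Lemma 2.5.** *Let $A,B$ be essential.*

1. *If $u\in D$ and $u\to c$ along $\partial A$, then $u\to c$ along $\partial A^*$. For each $\varepsilon>0$, the sets $A$ and $A^*$ agree on nearly all of $\{|u-c|\ge\varepsilon\}$.*
2. *If $A$ and $B$ are apart, then $A^*$ and $B^*$ are nested and have coarsely disjoint boundaries. More precisely, name the sides so that nearly all of $\partial A$ lies in $B^c$ and nearly all of $\partial B$ lies in $A^c$. Then $\{f_A\ge0\}\cap\{f_B\ge0\}=\emptyset$.*

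*Proof.* By Lemma 2.3(2), $f_A-(1_A-1_{A^c})\to0$ along $\{|u-c|\ge\varepsilon\}$. This gives (1), and hence the coarse disjointness in (2).

With the sides named as in (2), $\partial(A\cap B)$ is finite. So $A\cap B$ is finite, and transience gives $f_A+f_B\le0$. This harmonic function is either everywhere negative or identically zero. In the second case $A^*=(B^c)^*$, so $u$ has two different limits along the infinite set $\partial A^*$, which is impossible. Hence $f_A+f_B<0$. ∎

## 3. A finiteness theorem

**Proposition 3.1.** *Let $\mathcal A$ be a $G$-invariant family of half-spaces, each carrying one or more colours. Suppose that two members are nested whenever they carry different colours. Given $x_0,y_0\in G$, there is a bound on the size of any list of members that separate $x_0$ from $y_0$, carry pairwise different colours, and have pairwise coarsely disjoint boundaries.*

*Proof.* Add complements to $\mathcal A$, with the same colours.

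*Step 1: a nested family.* Let $\mathcal A'$ be the family of all cuts nested with every member of $\mathcal A$. Let $\mathcal N$ consist of the members of $\mathcal A'$ that are nested with every member of $\mathcal A'$. Then $\mathcal N$ is invariant, closed under complements, and pairwise nested.

We claim that if $A\subset B$ are members of $\mathcal A$ with different colours, then $A\subset\Sigma\subset B$ for some $\Sigma\in\mathcal N$. If $B$ crosses no member, take $\Sigma=B$.

Otherwise let $\mathcal K$ be the component of $B$ in the graph on $\mathcal A$ defined by crossing. Its members all have the same single colour, so $A$ is nested with each of them. An *atom* of $\mathcal K$ is a maximal set of points not separated by any member of $\mathcal K$.

Suppose a cut $Z$ is nested with every member of $\mathcal K$. For each member, choose a side of $Z$ contained in one of its sides. Crossing members must give the same choice. Hence one side of $Z$ lies in an atom, and $Z$ is nested with every atom. The atoms are also nested with the members of $\mathcal K$, so they belong to $\mathcal N$. Taking $Z=A$ shows that $A$ lies in an atom contained in $B$. This proves the claim.

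*Step 2: a real tree.* Put
$$\langle x,y\rangle=\{\Sigma\in\mathcal N: x\in\Sigma,\ y\notin\Sigma\}.$$
This set is linearly ordered by inclusion. A *strip* is a pair $(\Sigma,\Sigma')$ in $\mathcal N$ such that $\Sigma\subset A\subset A'\subset\Sigma'$ for some half-spaces $A,A'$ with coarsely disjoint boundaries. Its reverse $(\Sigma'^c,\Sigma^c)$ is also a strip. Strips in $\langle x,y\rangle$ are *disjoint* if the order intervals they span are disjoint.

If $gx\in\Sigma$ and $gy\notin\Sigma'$, then $g$ lies within a bounded distance of both $\partial A$ and $\partial A'$. Therefore:

**(3.1)** For a given strip, only finitely many $g\in G$ translate it into $\langle x,y\rangle$.

Suppose the proposition fails. By Step 1, $\langle x_0,y_0\rangle$ contains $n$ disjoint strips for every $n$. Let $\mathcal S_n$ consist of the translates of these $n$ strips and of their reverses.

For an order-convex subset $I$ of some $\langle x,y\rangle$, let $\ell_n(I)$ be the largest number of disjoint strips from $\mathcal S_n$ in $I$. This is finite by (3.1). It is additive up to an error of $1$ when $I$ is cut into two consecutive parts.

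For any $z$, the set $\langle x,y\rangle$ is the disjoint union of its initial segment $\langle x,y\rangle\cap\langle x,z\rangle$ and its final segment $\langle x,y\rangle\cap\langle z,y\rangle$. It follows that $\lambda_n=\max_{s\in S}\ell_n\langle1,s\rangle$ tends to infinity, and that the ultralimit $\ell=\lim\ell_n/\lambda_n$ is finite and additive.

Thus $\Delta(x,y)=\ell\langle x,y\rangle$ is a nonzero invariant pseudometric on $G$, with Gromov products
$$(y\mid z)_x=\ell\big(\langle x,y\rangle\cap\langle x,z\rangle\big).\tag{3.2}$$
Any two initial segments of a linear order are comparable, so $\Delta$ is $0$-hyperbolic. We obtain an isometric action on an $\mathbb R$-tree spanned by an orbit $x\mapsto\bar x$.

*Step 3: arc stabilizers are trivial.* Suppose $g\ne1$ fixes an arc. We may take it to be the subarc of some $[\bar x,\bar y]$ at distances $[a,b]$ from $\bar x$, with $a<b$. Put
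$$I=\langle x,y\rangle\cap g\langle x,y\rangle\cap g^{-1}\langle x,y\rangle .$$
Then $I=I_1\setminus I_0$ for two initial segments of $\langle x,y\rangle$. Here $I_0$ consists of the sets missing $gx$ or $g^{-1}x$, and $I_1$ of those missing both $gy$ and $g^{-1}y$. By (3.2), $\ell(I_0)\le a$ and $\ell(I_1)\ge b$. So $\ell(I)>0$.

For $z\in\Sigma$ put $p_z(\Sigma)=\ell\{\Sigma_1\in\mathcal N:z\in\Sigma_1\subset\Sigma\}$. For $\Sigma\in I$ and $k=g^{\pm1}$,
$$p_x(k\Sigma)=p_{k^{-1}x}(\Sigma)=p_x(\Sigma)+\Delta(k^{-1}x,y)-\Delta(x,y)=p_x(\Sigma).\tag{3.3}$$
The last equality holds because both segments pass through the fixed arc.

The set $I$ contains two disjoint strips. So it contains a strip $(\Sigma,\Sigma')$ with a positive length of $I$ on one side of it. Exchanging $x$ and $y$ if necessary, assume $p_x(\Sigma')<\ell(I_1)$. Replacing $g$ by $g^{-1}$ if necessary, assume $\Sigma\subset g\Sigma$.

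Suppose $g^j(\Sigma,\Sigma')$ lies in $I$. Then $g^{j+1}(\Sigma,\Sigma')$ lies in $\langle x,y\rangle$. Its lower end contains $\Sigma$, so it is outside $I_0$. By repeated use of (3.3), its upper end lies in $I_1$. By induction, all positive powers of $g$ translate the strip into $I$. Since $g$ has infinite order, this contradicts (3.1).

*Step 4: there is no global fixed point.* Suppose $G$ fixes a point $q$. Then $q\ne\bar1$. Each $s\in S$ fixes $[q,\bar1]\cap[q,\bar s]$ pointwise, so this intersection is $\{q\}$. Hence every segment $[\bar1,\bar s]$ begins with $[\bar1,q]$.

By (3.2), $\bigcap_{s\in S}\langle1,s\rangle$ has positive length, so it contains a strip. Then some half-space contains $1$ and none of its neighbours, which is impossible.

Apply Theorem R to the minimal subtree. It is not a line, since $G$ is nonamenable and acts faithfully. So $G$ splits over a cyclic subgroup, contrary to Lemma 2.2. ∎

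## 4. Functions with limits along prescribed sets

We use von Neumann dimension for random subspaces [Lü, Ga]. Let $G$ act on a probability space, preserving the measure. Let $V$ be a measurable equivariant family of closed subspaces of $D$. Regard $D/\mathbb R$ as a subspace of $\ell^2(E)$, where $E$ is the edge set, and let $V^\perp$ be the orthogonal complement of $V$ in $D/\mathbb R$. Define
$$\operatorname{codim}V=\mathbb E\sum_{e\in G\backslash E}\|\operatorname{proj}_{V^\perp}1_e\|^2 .$$
We need three standard properties.

- Codimension is countably subadditive under intersections.
- It vanishes only if $V=D$ a.s.
- Suppose we equivariantly attach $k(x)$ continuous linear functionals on $V$ to each $x\in G$. Passing to their common kernel increases the codimension by at most $\mathbb E\,k(1)$.

A random linear subspace is *large* if it contains such families $V$ of arbitrarily small codimension. Large subspaces are a.s. dense, and a countable intersection of large subspaces is large.

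We freely enlarge measure spaces by independent uniform labels, in order to make equivariant choices. All conditions on configurations used below are Borel or analytic, hence measurable.

### Rigid subgroups

For a nontrivial subgroup $P\le G$, let $L_P$ be the space of $u\in D$ for which there are numbers $u(gP)$ with
$$\sum_{g\in G}|u(g)-u(gP)|^2<\infty .$$
Then $u\to u(gP)$ along each coset $gP$. Call $P$ *rigid* if $L_P$ is dense in $D$. Nontrivial subgroups of rigid groups are rigid, and $G$ is not rigid.

If $P$ is rigid, then $L_P$ is large. Indeed, $L_P$ is the domain of the invariant lower semicontinuous quadratic form
$$u\mapsto\sum_{gP}\ \inf_c\sum_{x\in gP}|u(x)-c|^2 .$$
The bounded spectral subspaces of this densely defined closed form lie in $L_P$, and their codimensions tend to zero.

Let $L$ be the intersection of the spaces $L_P$ over all finitely generated rigid $P$, with $L=D$ if there are none. It is invariant and large. Each such $P$ defines a functional $\xi_P(u)=u(P)$ on $L$. The group $G$ acts on these functionals, with $(g\xi_P)(u)=u(gP)$. Since $gP$ and $gPg^{-1}$ are a bounded distance apart, $g\xi_P=\xi_{gPg^{-1}}$. Write $G_\xi$ for the stabilizer of $\xi$.

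**Lemma 4.1.** *If $\xi=\xi_P$, then $P\le G_\xi$ and $L\subset L_{G_\xi}$. So every $u\in L$ tends to $\xi(u)$ along $G_\xi$. Every nontrivial finitely generated $Q\le G_\xi$ is rigid, with $\xi_Q=\xi$. Finally, $G_\xi\ne G$.*

*Proof.* For $u\in L$, the function $g\mapsto u(gP)=(g\xi)(u)$ is constant on left cosets of $G_\xi$. All the assertions follow. ∎

### Limits of finite sets

The nonempty subsets of $G$ form a locally compact space. An *approximable family* is a standard $\sigma$-finite measure space $(\mathcal X,m)$ with a measure-preserving $G$-action, together with an equivariant map $\omega\mapsto M_\omega$ to infinite subsets of $G$, subject to one condition. The image of $m$ must be a vague limit of measures
$$m_n=c_n\sum_{g\in G}\operatorname{Dirac}(gM_n),\qquad M_n\text{ finite}.$$
In particular, $a=m\{1\in M_\omega\}$ is finite.

Let $\Pi_1,\Pi_2,\dots$ be independent Poisson processes on $\mathcal X$ with intensity $m$. Call their points *sample points*.

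**Proposition 4.2.** *There is a large random subspace $\Lambda\subset L$ such that each $u\in\Lambda$ has a limit $u(\omega)$ along $M_\omega$ for every sample point $\omega$, and*
$$\sum_{\omega\in\Pi_j}\ \sum_{x\in M_\omega}|u(x)-u(\omega)|^2<\infty\qquad\text{for every }j.\tag{4.1}$$

*Proof.* It suffices to treat one process $\Pi$ and then take intersections.

Fix $\theta\in(0,1)$. Independently for each $\omega\in\Pi$, mark each point of $M_\omega$ with probability $\theta$. Let $\mathcal R$ be the set of pairs of marked points belonging to the same $\omega$. Let $V$ be the space of $u\in D$ with $u(x)=u(y)$ for all $(x,y)\in\mathcal R$.

Make the same construction for $m_n$. There the sets are finite, so $V$ is defined by at most one condition per marked point. Its codimension is therefore at most $\theta\,m_n\{1\in M\}$.

On each finite window, the law of $\mathcal R$ for $m_n$ converges to its law for $m$. Moreover, $\|\operatorname{proj}_{V^\perp}1_e\|^2$ is the increasing limit of the corresponding quantities computed from finite windows of $\mathcal R$. Hence, for $m$, we get $\operatorname{codim}V\le\theta a$.

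For $x\in M_\omega$, choose a nearest marked point $\pi_\omega(x)$ of $M_\omega$. Call $(x,\omega)$ *bad* if $d(x,\pi_\omega(x))>R$, or if $x$ lies in more than $R$ sets of the process. For large $R$, the expected number of bad pairs with $x=1$ is less than $\theta$. Impose $u(x)=u(\pi_\omega(x))$ for all bad pairs. The resulting subspace of $V$ has codimension at most $\theta(a+1)$. On it, the sum in (4.1) is at most
$$R\sum_{d(x,y)\le R}|u(x)-u(y)|^2<\infty.\qquad∎$$

**Lemma 4.3.** *Let $P\ne1$ be a subgroup of $G$. Let $Z\subset\mathcal X$ have positive measure, with $1\in M_\omega$ for all $\omega\in Z$. Suppose that a.s., for every $u\in\Lambda$, the value $u(\omega)$ at a sample point $\omega\in gZ$ depends only on the coset $gP$. Then $P$ is rigid. In particular, nontrivial amenable subgroups are rigid.*

*Proof.* Call this value $\bar u(g)$. Let $Y_J$ be the set of $g$ such that $gZ$ meets $\Pi_1\cup\dots\cup\Pi_J$. Then $\mathbb P(1\notin Y_J)=e^{-Jm(Z)}$, and (4.1) gives $u-\bar u\in\ell^2(Y_J)$.

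On a closed subspace of $\Lambda$, the functional $u\mapsto u(g)-\bar u(g)$ is continuous by the Banach–Steinhaus theorem. Require it to vanish for all $g\notin Y_J$. This produces closed subspaces of $L_P$ of arbitrarily small codimension, so $L_P$ is dense.

If $P$ is amenable, Følner sets show that its left cosets, with counting measure, form an approximable family. Take $Z=\{P\}$. ∎

## 5. Indivisible sets

Call $N\subset G$ *divisible* if some $w\in D$ takes only the values $0$ and $1$ on $N$, each infinitely often. Otherwise $N$ is *indivisible*. From (2.3) we obtain:

**(5.1)** If $N$ is indivisible and some $u\in D$ has different limits along $N$ and $\partial B$, then nearly all of any bounded neighbourhood of $N$ lies in one side of $B$.

Fix $r$ and $\rho\ge2r+\delta$. Regard a subset of $G$ as a graph by joining points at distance at most $\rho$.

**Proposition 5.1.** *Consider a standard $\sigma$-finite measure space with a measure-preserving $G$-action, equivariantly parametrizing pairs of infinite sets $M\subset N\subset G$. Suppose that $\{1\in M\}$ has finite measure, and that almost every pair satisfies:*

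1. *$N$ is connected, and every infinite subset of $N$ with finite boundary in $N$ contains infinitely many points of $M$;*
2. *the functions $u\in D$ such that, for some $c$, $u-c\in\ell^2(M)$ and $u\to c$ along $N$, are dense in $D$;*
3. *some essential cut $B$ has $\partial B$ within distance $r$ of $N$.*

*Then almost every $N$ is indivisible.*

*Proof.* We begin with a consequence of mass transport.

**(5.2)** An equivariantly chosen nonempty set $Y\subset N$ has, almost everywhere, infinite intersection with every infinite $Z\subset N$ of finite boundary.

To see this, let each point of $M$ divide a unit mass equally among the points of $Y$ nearest to it in the graph $N$. The mass received at $1$ has finite integral. If $Y\cap Z$ were finite, the infinitely many points of $M\cap Z$ would send their mass to a finite set, and some point would receive infinite mass. This proves (5.2).

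A function dividing $N$ partitions it into two infinite sets with finite boundary. So a divisible $N$ has at least two ends. We treat two ends and more than two ends separately.

*Exactly two ends.* Call the ends $+$ and $-$. Let $R$ be least such that some $R$-ball in $N$ separates them, and let $Y$ be the set of centres of such balls. By (5.2), $Y$ accumulates at both ends. For $x\in Y$, let $N_x$ be the component of the complement of its ball that contains the end $+$.

Assign each edge of $\partial B$ to a point of $N$ within distance $r$. Edges in a common 2-cell are then assigned to equal or adjacent points. Let $\gamma_x$ be the restriction of $d1_B$ to the edges assigned to $N_x$.

The cochain $d\gamma_x$ is supported within a fixed distance of $x$, and there are finitely many possibilities for it up to translation. By (2.2), $d\gamma_x=d\beta_x$ with $\beta_x$ supported within a fixed distance of $x$. For $x,y\in Y$ the set $N_x\triangle N_y$ is finite. So
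$$\gamma_x-\beta_x-\gamma_y+\beta_y$$
is a finitely supported cocycle. By (2.1), it sums to zero along every proper bi-infinite path.

By (2) and Lemma 2.4(2), there is such a path with one tail in $B$ and one in $B^c$, which meets each bounded neighbourhood of $N$ in a finite set. Take $x$ far toward $-$ and $y$ far toward $+$. Along this path the cocycle then agrees with $d1_B$, whose sum is $\pm1$. So this case occurs only on a null set.

*At least three ends.* Suppose that divisible $N$ with at least three ends occur with positive measure, and restrict to them. For some $R$, with positive measure there are points of $M$ whose $R$-balls have at least three infinite complementary components in $N$. Using labels, select an equivariant set $Y_0$ of such points with disjoint balls. Restrict to the set, of positive measure, where $Y_0\ne\emptyset$. Let $a\in(0,\infty)$ be the measure of $\{1\in Y_0\}$.

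From each $x\in Y_0$, draw three arrows to points of $Y_0$ in three different complementary components of its ball. This is possible by (5.2).

A finite set $K\subset Y_0$ spans at most $2|K|$ arrows. To check this, contract the balls about the points of $K$, and choose a finite tree containing $K$ with all its leaves in $K$. The number of arrows from $x$ to $K$ is at most the degree of $x$ in this tree. The degrees of the vertices in $K$ sum to at most $2|K|-2$.

The arrows have intensity $3a$. Discard those longer than a large constant, so that the remaining intensity exceeds $5a/2$.

Now repeatedly delete finite sets $K$ joined to the other remaining points by fewer than $|K|/2$ arrows. This can be done equivariantly, in rounds. In each round fix a diameter bound, give the eligible sets fresh labels, and delete those whose label is least among the eligible sets they meet. Use each diameter bound infinitely often. Then a.s. no eligible set remains in the limit.

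Deleting $K$ removes at most $5|K|/2$ arrows. By mass transport, the deleted arrows have intensity at most $5a/2$. So with positive measure a nonempty set $Y$ survives. Its arrow graph has bounded degree, edges of bounded length in $G$, and Cheeger constant at least $1/2$. Cheeger's inequality gives
$$\|u-c\|_{\ell^2(Y)}\le C\|du\|$$
for all $u$ and $c$ as in (2). By density, every $w\in D$ lies in $\mathbb R+\ell^2(Y)$ when restricted to $Y$, and so has a limit along $Y$. But by (5.2), a function dividing $N$ takes both values infinitely often on $Y$. This is a contradiction. ∎

Apply the proposition to the cosets of a subgroup, with $M=N$ and $\rho$ large. This gives:

**(5.3)** If the boundary of an essential cut lies in a bounded neighbourhood of a finitely generated rigid subgroup $P$, then $P$ is indivisible.

## 6. The subgroup $H$

**Proposition 6.1.** *There is a finitely generated, nonamenable, active subgroup $H\le G$ such that:*

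1. *either $H=G$, or $H$ is a vertex stabilizer in a minimal simplicial $G$-tree with finitely generated, one-ended, rigid edge stabilizers;*
2. *no cut whose boundary lies in a bounded neighbourhood of a finitely generated rigid subgroup splits $H$.*

*Proof.* Consider all essential cuts $A$ with $\partial A$ in a bounded neighbourhood of some finitely generated rigid $P$. Give $A$ and $A^*$ the colour $\xi_P$.

*A tree.* Let $A,A'$ have colour $\xi$, and let $B$ have colour $\eta\ne\xi$. By Lemma 4.1, $\partial A$ and $\partial A'$ lie near a single finitely generated rigid subgroup of $G_\xi$. By (5.3) and (5.1), nearly all of $\partial A\cup\partial A'$ lies in one side of $B$. Say that this side *faces* $\xi$. In particular, cuts of different colours are apart. By Lemma 2.5 and Proposition 3.1, the half-spaces $A^*$ separating two given points carry only finitely many colours.

An *atom of $\xi$* is a maximal set of points not separated by any $A^*$ of colour $\xi$. Let $U_{\xi\eta}$ be the union of the sides of these $A^*$ that correspond to the sides of $A$ facing away from $\eta$. By Lemma 2.5(2), $U_{\xi\eta}\cap U_{\eta\xi}=\emptyset$. The complement of $U_{\xi\eta}$ is a single atom of $\xi$, so every atom of $\xi$ has a side contained in $U_{\xi\eta}$. Hence the atoms of all colours are pairwise nested. Only finitely many of them separate two given points.

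Let $T$ be the simplicial tree dual to this nested family [DD, Chapter II]. It comes with an equivariant map $g\mapsto go$ from $G$ to its vertices, under which the half-trees pull back to the atoms and their complements. If the family is empty, $T$ is a point.

Each edge of $T$ comes from a finite nonempty set of colours, which its stabilizer permutes. So a nontrivial finitely generated subgroup $C$ of an edge stabilizer has a finite-index normal subgroup $C_0$ fixing some colour $\xi$. By Lemma 4.1, $\xi=\xi_{C_0}$. Since $C$ normalizes $C_0$, it fixes $\xi$, and so $C$ is rigid.

*Choice of $H$.* If $G$ fixes a point of $T$, let $H=G$. Otherwise subdivide $T$ to remove inversions and apply Lemma 2.2. The edge stabilizers of the resulting tree $T'$ are finitely generated, one-ended and rigid. If all vertex stabilizers of $T'$ were rigid, adjacent ones would define the same functional. This functional would be fixed by $G$, contrary to Lemma 4.1. Let $H$ be a nonrigid vertex stabilizer.

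By Lemma 4.3, $H$ is nonamenable. If it were not active, every $u\in D$ would lie in $\mathbb R+\ell^2$ on every coset of $H$. The spectral gap of $H$, summed over cosets, would then give $L_H=D$. So $H$ is active.

*Property (2).* The group $H$ fixes a point $v$ of $T$. Suppose $A$ splits $H$ and $\partial A$ lies near a finitely generated rigid $P$. Put $\xi=\xi_P$. By Lemma 2.4(2), some $u\in L$ fails to tend to $\xi(u)$ along either $H\cap A$ or $H\setminus A$. So $A$ is essential, by Lemma 2.4(1). By Lemma 2.5(1), the same failure occurs on both sides of $A^*$.

At most one atom of $\xi$ has $v$ in its open half-tree. So one side $A'$ of $A^*$ is a union of atoms whose open half-trees miss $v$. For $h\in H\cap A'$, the segment $[v,ho]$ meets an edge of colour $\xi$. Hence $[v,o]$ meets an edge of colour $h^{-1}\xi$, and there are finitely many possibilities for $h^{-1}\xi$.

Thus $H\cap A'$ lies in a bounded neighbourhood of $G_\xi$. By Lemma 4.1, $u\to\xi(u)$ along it, a contradiction. ∎

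### Extending cuts from $H$ to $G$

Fix this $H$. If $H\ne G$, let $v_0$ be its vertex in the tree of Proposition 6.1(1). Let $e_1,\dots,e_k$ represent the $H$-orbits of edges at $v_0$, with stabilizers $C_1,\dots,C_k$. If $H=G$, put $k=0$.

Choose a finite symmetric generating set $S_H\not\ni 1$ of $H$ containing generators of each $C_i$. Write $\partial_H$ for boundaries in this Cayley graph. The proof of Proposition 6.1(2) applies to the walk defined by $S_H$. Put $L_0=\bigcap_iL_{C_i}$, with $L_0=D$ if $k=0$. Then $L\subset L_0$.

Each edge $he_i$ determines a *peripheral coset* $C=hC_i$. Let $O_C$ be the set of $g$ such that $gv_0$ lies beyond that edge. These sets partition $G\setminus H$. Each $\partial O_C$ lies within a uniform distance of $C$, because $\partial O_{C_i}$ consists of finitely many $C_i$-orbits.

Let $A\subset H$, and let $M=M(A)$ be the set of endpoints of $\partial_HA$. If $C\cap M$ is finite, then one of $C\cap A$ and $C\setminus A$ is finite, since $C$ is one-ended. Call that set $F_C$. If $C\cap M$ is infinite, put $F_C=C$. Define
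$$\widehat A=A\cup\bigcup\{O_C: C\setminus A\text{ is finite}\},\qquad M^+=M\cup\bigcup_CF_C .$$
In the Cayley graph of $C$, every component of $F_C$ contains a point of $M$.

**Lemma 6.2.**

1. *$\partial\widehat A$ lies within a distance $r$ of $M^+$, where $r$ is independent of $A$.*
2. *If $u\in L_0$ and $u\to c$ along $M$, then $u\to c$ along $M^+$.*
3. *Let $\rho$ exceed the lengths in $G$ of the elements of $S_H$. Each infinite $\rho$-component $N$ of $M^+$ satisfies condition (1) of Proposition 5.1 with the subset $M\cap N$.*
4. *If $A$ and $H\setminus A$ are infinite, then $M$ is infinite.*

*Proof.* (1) On $C\setminus F_C$, the function $1_A$ equals the constant value of $1_{\widehat A}$ on $O_C$. Consider an edge of $\partial\widehat A$. Replace each endpoint that lies in some $O_C$ by a nearby point of $C$. Either one of the new points lies in its set $F_C$, or we obtain two nearby points of $H$ separated by $A$. In both cases the edge is near $M^+$.

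(2) Given $\varepsilon$, nearly every $C$ satisfies $|u-u(C)|\le\varepsilon$ on $C$ and $|u-c|\le\varepsilon$ on $C\cap M$. If such a $C$ has $F_C\ne\emptyset$, then $|u-c|\le3\varepsilon$ on $C$. For each of the finitely many other $C$, either $F_C$ is finite, or $u(C)=c$ and $u\to c$ along $C$.

(3) Suppose $Z\subset N$ is infinite with finite boundary, and $Z\cap M$ is finite. Any component of an $F_C$ that meets $Z$ contains either a point of $Z\cap M$ or an endpoint of a boundary edge of $Z$. So only finitely many such components meet $Z$. One of them meets $Z$ in an infinite set, and it must be a whole coset $C$ with $C\cap M$ infinite. As $C$ is one-ended, $Z$ contains nearly all of $C$. This is a contradiction.

(4) If $M$ is finite, then so are $M^+$ and $\partial\widehat A$. But $G$ is one-ended. ∎

### The isoperimetric inequality

Call a finite set $\alpha$ of edges of $H$ *minimal* if $|\alpha\triangle\partial_HF|\ge|\alpha|$ for every finite $F\subset H$. Let $\operatorname{def}_R(\alpha)$ be the number of $x\in H$ such that the restriction of $\alpha$ to the $R$-ball about $x$ is not a mod 2 coboundary on that ball. Consider the statement

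**(I)** There are $R,C$ such that $|\alpha|\le C\operatorname{def}_R(\alpha)$ for every minimal $\alpha$.

We show that both (I) and its negation lead to a contradiction.

## 7. The case where (I) holds

Let $\mathcal B$ be the space of bounded functions in $L_0$. It is $G$-invariant and closed under composition with Lipschitz functions. A *point cut* is an essential cut $B$ such that every $v\in\mathcal B$ has a limit along $\partial B$. Its colour is the resulting functional on $\mathcal B$.

**Lemma 7.1.** *Point cuts have only countably many colours.*

*Proof.* Let $B,B'$ have different colours. Choose $v\in\mathcal B$ with limit $0$ along $\partial B$ and limit $1$ along $\partial B'$. We claim that $w=1_{B'}\psi(v)$ lies in $\mathcal B$. By (2.3), it remains to bound $\sum_C\inf_c\sum_{x\in C}|w(x)-c|^2$, where $C$ runs over the cosets $gC_i$.

If $1_{B'}$ is constant on $C$, the term for $w$ is at most the term for $\psi(v)$. All other cosets pass within a fixed distance of $\partial B'$. On nearly all of these, $v>2/3$ throughout, so $w=0$.

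Consider one of the finitely many remaining cosets. If $v(C)=1$, then $w=0$ on nearly all of $C$. Otherwise $C$ is coarsely disjoint from $\partial B'$. Since $C$ is one-ended, $1_{B'}$ is then constant on nearly all of $C$. In both cases the term is finite, which proves the claim.

So $w$ has a limit along $\partial B$. By (2.3), nearly all of $\partial B$ lies in one side of $B'$. By symmetry, $B$ and $B'$ are apart. Apply Proposition 3.1 to the half-spaces $B^*$. Only finitely many colours cross each edge, and there are countably many edges. ∎

Now assume (I). By Lemma 2.4(2) and composition with a Lipschitz function, there are $u\in\mathcal B$ and rays $\gamma_0,\gamma_1$ in $H$ with $u=i$ on $\gamma_i$. For each $t\in(\frac13,\frac23)$ we will construct a point cut along whose boundary $u\to t$. This contradicts Lemma 7.1.

**Approximate point cuts.** Let $\mathcal F\subset\mathcal B$ be a finite set containing $u$, and let $0<\varepsilon<1/100$. Apply Lemma 2.1 at a level $t'$ with $|t'-t|<\varepsilon$. Each ray eventually stays in one side of each $A_i$. By Lemma 2.1(1), some $A_i$ separates the tails of the two rays.

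Intersect the appropriate side of this cut with $H$. We obtain a set $A\subset H$ and numbers $c(v)$ for $v\in\mathcal F$, with $c(u)=t'$ and $|c(v)|\le\|v\|_\infty+1$, such that:

- $A$ contains a tail of $\gamma_1$ and misses a tail of $\gamma_0$;
- $|v-c(v)|\le\varepsilon$ on nearly all of $\partial_HA$, for each $v\in\mathcal F$.

For an edge $e$ of $H$, let $\phi_v(e)$ be the larger of the values of $(|v-c(v)|-\varepsilon)_+$ at its endpoints. Let $U$ be the set of edges on which some $\phi_v$ is positive. Then $\partial_HA\cap U$ is finite. Change $A$ by a finite set so as to minimize $|\partial_HA\cap U|$. This preserves both properties above.

Every $\alpha\subset\partial_HA\cap U$ is now minimal. Indeed, for finite $F$,
$$|\partial_HA\cap U|\le|\partial_H(A\triangle F)\cap U|\le|\partial_HA\cap U|-|\alpha|+|\alpha\triangle\partial_HF| .$$

**Lemma 7.2.** *For $v\in\mathcal B$ and $\eta>0$ there is a finite set $K(v,\eta)\subset H$, independent of $\mathcal F$, $\varepsilon$ and $A$, with the following property. If $v\in\mathcal F$, then $|v-c(v)|\le\varepsilon+\eta$ on $M(A)\setminus K(v,\eta)$.*

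*Proof.* Write $\phi=\phi_v$. For $s>0$, put $\alpha_s=\{e\in\partial_HA:\phi(e)^2>s\}$. A ball on which $\alpha_s$ is not a coboundary contains both an edge of $\alpha_s$ and an edge of $\partial_HA\setminus\alpha_s$.

Write $e\sim e'$ if $e,e'\in\partial_HA$ lie in a common $R$-ball. Apply (I) to $\alpha_s$, integrate over $s$, and use Cauchy–Schwarz:
$$\sum_{e\in\partial_HA}\phi(e)^2\le C'\sum_{e\sim e'}|\phi(e)^2-\phi(e')^2|\le C''\Big(\sum_{e\in\partial_HA}\phi(e)^2\Big)^{1/2}\|dv\| .$$
The left side is finite, so it is at most $(C''\|dv\|)^2$. The constant $C''$ does not depend on $\mathcal F$, $\varepsilon$ or $A$.

Choose $n$ with $n\eta^2/4>(C''\|dv\|)^2$. Let $K(v,\eta)$ be the set of $x\in H$ such that $v$ varies by at least $\eta/2$ on the ball of radius $n(2R+2)$ about $x$ in $H$. This set is finite.

Suppose an edge $e\in\partial_HA$ has an endpoint outside $K(v,\eta)$ at which $|v-c(v)|>\varepsilon+\eta$. By (I), every nonempty $\alpha\subset\partial_HA\cap U$ has positive defect. So some edge of $\partial_HA\setminus\alpha$ shares an $R$-ball with an edge of $\alpha$. Starting from $\{e\}$ and adding one edge at a time, we find $n$ edges of $\partial_HA$ with $\phi>\eta/2$. This contradicts the choice of $n$. ∎

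**Passing to the limit.** Direct the pairs $(\mathcal F,\varepsilon)$ by increasing $\mathcal F$ and decreasing $\varepsilon$. By compactness, along a subnet the sets $A$ converge pointwise to a set $A_t\subset H$, and each $c(v)$ converges to a number $c_t(v)$. We have $c_t(u)=t$. By Lemma 7.2, every $v\in\mathcal B$ tends to $c_t(v)$ along $M(A_t)$.

After their last visits to $K(u,1/10)$, the two rays avoid every $M(A)$. So these fixed tails lie on opposite sides of every $A$, and hence of $A_t$. By Lemmas 6.2 and 2.4(1), $\widehat{A_t}$ is a point cut along whose boundary $u\to t$. This is the required contradiction.

## 8. The case where (I) fails

Choose minimal sets $\alpha_n$ with $|\alpha_n|>n\operatorname{def}_n(\alpha_n)$. On the locally compact space of nonempty edge sets of $H$, consider the measures
$$\nu_n=|\alpha_n|^{-1}\sum_{h\in H}\operatorname{Dirac}(h\alpha_n).$$
Let $E_0$ be a set of representatives for the edge orbits of $H$. Then $\sum_{e\in E_0}\nu_n\{e\in\alpha\}=1$. So a subsequence converges vaguely to an $H$-invariant measure $\nu$ with the same normalization.

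For fixed $R$, the set of $\alpha$ that fail to be a coboundary on the $R$-ball about $1$ is compact and open. Its $\nu_n$-measure tends to $0$. Therefore $\nu$-almost every $\alpha$ equals $\partial_HA$ for some $A\subset H$, which is unique up to complement.

**Lemma 8.1.** *For $\nu$-almost every $\alpha$, the set $A$ splits $H$.*

*Proof.* For a Borel set $\mathcal O$ of finite measure, put $F_{\mathcal O}(\alpha)=\{x\in H:x^{-1}\alpha\in\mathcal O\}$. Then
$$\sum_{e\in E_0}\nu\{e\in\alpha\triangle\partial_HF_{\mathcal O}(\alpha)\}\ge1.\tag{8.1}$$
For compact open $\mathcal O$, this follows from the minimality of $\alpha_n$ by passing to the limit. The general case follows by approximating $\mathcal O$ in measure.

Let $Q$ be the Markov operator $Q\varphi(\alpha)=|S_H|^{-1}\sum_{s\in S_H}\varphi(s^{-1}\alpha)$. On each $L^2(\nu_n)$, its norm is at most the spectral radius of $H$, which is less than $1$. Testing on locally constant functions of compact support gives the same bound on $L^2(\nu)$.

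Hence the expected number of visits of the walk from $1$ to endpoints of $\alpha$,
$$\Phi=\sum_{j\ge0}Q^j1_{\{1\text{ is an endpoint of }\alpha\}},$$
lies in $L^2(\nu)$.

Call a side of $A$ *negligible* if the walk eventually stays in it with probability zero. Let $\mathcal O$ be the set of $\alpha$ for which the side containing $1$ is negligible. Then $\Phi\ge1$ on $\mathcal O$, so $\nu(\mathcal O)<\infty$. The set $F_{\mathcal O}(\alpha)$ is the union of the negligible sides.

The set of $\alpha$ with both sides negligible is invariant and has finite measure. It is null because $\|Q\|<1$. If exactly one side is negligible, then $\alpha\triangle\partial_HF_{\mathcal O}(\alpha)$ is empty. If neither is, it equals $\alpha$. So (8.1) shows that almost everywhere neither side is negligible. ∎

Lift $\nu$ to the sets $A$, counting both sides. Translate this measure to every left coset of $H$ and sum. The result is a $G$-invariant measure $m$ on the space $\mathcal X$ of nonempty subsets $A$ of cosets $gH$. Define $M(A)$, $M^+(A)$ and $\widehat A$ by translation.

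By Lemmas 8.1 and 6.2(4), $M(A)$ is almost everywhere infinite. So $A\mapsto M(A)$ is an approximable family, approximated by the vertex sets of the $\alpha_n$. Take sample points and the large subspace $\Lambda$ of Proposition 4.2. By Lemma 6.2(2), each $u\in\Lambda$ has a limit $u(A)$ along $M^+(A)$, for every sample point $A$.

### Pieces

Take $r$ from Lemma 6.2(1), and take $\rho\ge2r+\delta$ large enough for Lemma 6.2(3). Edges of $\partial\widehat A$ within distance $r$ of different $\rho$-components of $M^+(A)$ share no 2-cell. So the edges near one component $N$ form a mod 2 cocycle, which is the boundary of a cut $B$.

Call $(A,N,B)$ a *piece* if $B$ splits the coset containing $A$. Let $\mu$ be the invariant measure on pieces obtained by integrating counting measure against $m$. A *sample piece* is a piece whose first entry is a sample point.

Almost surely, every sample point $A$ has a piece. Indeed, Lemma 2.4(2) gives $u\in\Lambda$ and two rays in the coset, on opposite sides of $A$, along which $u$ has limits different from $u(A)$. Their tails avoid any given neighbourhood of $M^+(A)$. A path joining the tails crosses $\partial\widehat A$ an odd number of times, so one of the cuts $B$ separates them. This cut splits the coset, by Lemma 2.4(1). Hence $\mu\ne0$.

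The two parts of Lemma 2.4 also show that the cut $B$ of every sample piece is essential. Proposition 5.1 therefore applies to the pairs $M(A)\cap N\subset N$. Its condition (1) is Lemma 6.2(3), and its condition (2) holds because $\Lambda$ is dense. So $\mu$-almost every $N$ is indivisible.

Call two pieces *unlinked* if their half-spaces $B^*$ are nested and have coarsely disjoint boundaries. Otherwise call them *linked*. By (5.1) and Lemma 2.5(2), almost surely:

**(8.2)** If sample pieces over $A$ and $A'$ are linked, then $u(A)=u(A')$ for all $u\in\Lambda$.

For a set $Z$ of pieces, let $\operatorname{Supp}(Z)$ be the support in $2^G$ of the image of $\mu|_Z$ under $B\mapsto B^*$, with $\emptyset$ and $G$ removed. It consists of half-spaces, because having a finite component is an open condition. Crossing is also an open condition. So if almost all pairs in $Z\times Z'$ are unlinked, then every member of $\operatorname{Supp}(Z)$ is nested with every member of $\operatorname{Supp}(Z')$.

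### Linked pairs have positive measure

Suppose not. Then the support of the set of all pieces is an invariant nested family of half-spaces. Give each member its own colour.

Some edge lies in $\partial B^*$ for a set of pieces of positive measure. A generic $n$-tuple of these pieces is pairwise unlinked. Their half-spaces are distinct, since their boundaries are infinite and coarsely disjoint. As $n$ is arbitrary, this contradicts Proposition 3.1.

### A rigid subgroup

For a piece $b$, let $Y_b$ be the set of pieces linked to it. Since $\mu$ is $\sigma$-finite with separable measure algebra, there is a set $Y$ with $0<\mu(Y)<\infty$ such that
$$Z=\{b:\mu(Y_b\cap Y)>\mu(Y)/2\}$$
has positive measure. Any two members of $Z$ are both linked to all pieces in some set of positive measure. Shrinking $Z$ and translating it, we may also assume that $1\in M(A)$ throughout $Z$.

Let $P$ be the subgroup generated by those $g$ for which linked pairs have positive measure in $Z\times gZ$. Give the members of $g\operatorname{Supp}(Z)$ the colour $gP$. If $gP\ne g'P$, then almost all pairs in $gZ\times g'Z$ are unlinked. So half-spaces of different colours are nested.

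Suppose an edge is crossed by members of $g_1\operatorname{Supp}(Z),\dots,g_n\operatorname{Supp}(Z)$, where the cosets $g_iP$ are distinct. Each $g_iZ$ then contains a set of positive measure of pieces whose half-spaces cross that edge. A generic choice of one piece from each set is pairwise unlinked. So Proposition 3.1 bounds $n$.

Thus each edge is crossed by finitely many colours. Equivalently, the edges crossed by members of $\operatorname{Supp}(Z)$ lie in finitely many $P$-orbits. We conclude:

**(8.3)** The boundary of each member of $\operatorname{Supp}(Z)$ lies in a bounded neighbourhood of $P$. In particular, $P\ne1$.

There are infinitely many independent Poisson processes, so the following hold almost surely. Any two sample pieces in $gZ$ are linked to a common sample piece. If linked pairs have positive measure in $gZ\times g'Z$, then some pair of sample pieces in $gZ\times g'Z$ is linked.

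By (8.2), for $u\in\Lambda$ and a sample piece $(A,N,B)\in gZ$, the value $u(A)$ therefore depends only on $gP$. Apply Lemma 4.3 to the projection of $Z$ to $\mathcal X$. It shows that **$P$ is rigid**.

### The contradiction

Choose a sample piece $(A,N,B)\in Z$ with $B^*\in\operatorname{Supp}(Z)$. Its coset is $H$, because $1\in M(A)$. By Lemmas 2.4(2) and 2.5(1), there is $u\in\Lambda$ with $u\to u(A)$ along $\partial B^*$, and there are rays of $H$ on opposite sides of $B^*$ along which $u$ has limits different from $u(A)$.

Partition $\partial B^*$ by the equivalence relation generated by lying in a common 2-cell. Each class is a mod 2 cocycle, and so is the boundary of a cut. By parity, one of these cuts, say $A_0$, separates the tails of the two rays. By Lemma 2.4(1), $A_0$ splits $H$.

By (8.3), we can assign to each edge of $\partial A_0$ an element of $P$ within a bounded distance. Edges in a common 2-cell receive elements a bounded distance apart. So all the assigned elements lie in one coset $pP_0$, where $P_0$ is generated by the elements of $P$ of some bounded length.

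Thus $\partial A_0$ lies in a bounded neighbourhood of the finitely generated group $pP_0p^{-1}\le P$. This group is nontrivial because $\partial A_0$ is infinite, so it is rigid. This contradicts Proposition 6.1(2).

Both (I) and its negation are impossible. So the assumption $b_1^{(2)}(G)>0$ is false, and **Theorem A is proved.** ∎

## 9. Proofs of the corollaries

**Proof of Corollary B.** A $PD_n$-group is torsion-free and of type $FP$, with $H^i(G;\mathbb ZG)=0$ for $i\ne n$. For $n\ge3$, Theorem A gives $b_1^{(2)}=0$. Also $b_0^{(2)}=0$, since the group is infinite. Poincaré duality, applied to the orientation-preserving subgroup, gives $b_i^{(2)}=b_{n-i}^{(2)}$. This proves (1) and the Singer conjecture in (2).

A closed topological manifold has the homotopy type of a finite complex. So the $L^2$ Euler–Poincaré formula [Lü] gives $\chi(M)=b_2^{(2)}(M)$.

For a closed oriented 4-manifold, the signature equals the $L^2$-signature of the universal cover. This is due to Atiyah [At] in the smooth case; see [LS] for the topological case. The $L^2$-signature is at most $b_2^{(2)}(M)$ in absolute value. ∎

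**Proof of Corollary C.** Kielak [Ki] proved that an infinite, finitely generated, virtually RFRS group virtually maps onto $\mathbb Z$ with finitely generated kernel if and only if $b_1^{(2)}=0$. Together with Corollary B, this gives (1).

For (2), a finitely generated kernel of a map from a $PD_3$-group onto $\mathbb Z$ is a $PD_2$-group [HK]. It is therefore a closed surface group [EM, EL]. The Dehn–Nielsen theorem realizes the extension by a surface bundle.

For (3), a Poincaré submersion onto $S^1$ forces $\chi=0$ by the Wang sequence, and $\chi$ is multiplicative in finite covers.

Conversely, suppose $\chi(M)=0$. By Corollary B(1) and the Euler–Poincaré formula, all $L^2$-Betti numbers of $M$ vanish. By [FIK], an RFRS $PD_4$-group with $b_1^{(2)}=b_2^{(2)}=0$ has a finite-index subgroup $K\rtimes\mathbb Z$ with $K$ an orientable $PD_3$-group.

The subgroup $K$ is RFRS. By (2), it has a characteristic finite-index subgroup $K_1=\pi_1(F)$, where $F$ is a closed orientable surface bundle over the circle. The manifold $F$ is Haken, so every outer automorphism of $K_1$ is induced by a homeomorphism [Wa]. Hence the finite-index subgroup $K_1\rtimes\mathbb Z$ is the fundamental group of an aspherical $F$-bundle over $S^1$. The corresponding finite cover of $M$ is homotopy equivalent to this bundle, and its map to $S^1$ is a Poincaré submersion. ∎

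## References

[ADL] M. Albanese, L. F. Di Cerbo, L. Lombardi, *Aspherical complex surfaces, the Singer conjecture, and Gromov–Lück inequality $\chi\ge|\sigma|$*, arXiv:2311.10226.

[Ag] I. Agol, *Criteria for virtual fibering*, J. Topol. 1 (2008).

[An] M. T. Anderson, *$L^2$ harmonic forms and a conjecture of Dodziuk–Singer*, Bull. Amer. Math. Soc. 13 (1985).

[At] M. F. Atiyah, *Elliptic operators, discrete groups and von Neumann algebras*, Astérisque 32–33 (1976).

[BK] R. Burton, M. Keane, *Density and uniqueness in percolation*, Comm. Math. Phys. 121 (1989).

[BLS] I. Benjamini, R. Lyons, O. Schramm, *Percolation perturbations in potential theory and random walks*, in Random Walks and Discrete Potential Theory, Cambridge Univ. Press, 1999.

[BM] M. Bestvina, G. Mess, *The boundary of negatively curved groups*, J. Amer. Math. Soc. 4 (1991).

[Bo] B. H. Bowditch, *Treelike structures arising from continua and convergence groups*, Mem. Amer. Math. Soc. 139 (1999).

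[Ch] S.-S. Chern, *On curvature and characteristic classes of a Riemann manifold*, Abh. Math. Sem. Univ. Hamburg 20 (1955).

[DD] W. Dicks, M. J. Dunwoody, *Groups Acting on Graphs*, Cambridge Univ. Press, 1989.

[DO] M. Davis, B. Okun, *Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups*, Geom. Topol. 5 (2001).

[EL] B. Eckmann, P. Linnell, *Poincaré duality groups of dimension two, II*, Comment. Math. Helv. 58 (1983).

[EM] B. Eckmann, H. Müller, *Poincaré duality groups of dimension two*, Comment. Math. Helv. 55 (1980).

[FIK] S. P. Fisher, G. Italiano, D. Kielak, *Virtual fibring of Poincaré-duality groups*, arXiv:2506.14666.

[Ga] D. Gaboriau, *Invariant percolation and harmonic Dirichlet functions*, Geom. Funct. Anal. 15 (2005).

[Gr] M. Gromov, *Kähler hyperbolicity and $L_2$-Hodge theory*, J. Differential Geom. 33 (1991).

[Gu] V. Guirardel, *Actions of finitely generated groups on $\mathbb R$-trees*, Ann. Inst. Fourier 58 (2008); arXiv:math/0607295.

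[HK] J. A. Hillman, D. H. Kochloukova, *Finiteness conditions and $PD_r$-group covers of $PD_n$-complexes*, Math. Z. 256 (2007).

[Ka] M. Kapovich, *Energy of harmonic functions and Gromov's proof of Stallings' theorem*, Georgian Math. J. 21 (2014).

[Ki] D. Kielak, *Residually finite rationally solvable groups and virtual fibring*, J. Amer. Math. Soc. 33 (2020).

[KKL] D. Kirstein, C. Kremer, W. Lück, *Some problems and conjectures about $L^2$-invariants*, arXiv:2311.17830.

[Kl] J. R. Klein, *Poincaré submersions*, Algebr. Geom. Topol. 5 (2005), 23–29.

[Le] G. Levitt, *Non-nesting actions on real trees*, Bull. London Math. Soc. 30 (1998).

[LL] J. Lott, W. Lück, *$L^2$-topological invariants of 3-manifolds*, Invent. Math. 120 (1995).

[LS] W. Lück, T. Schick, *Various $L^2$-signatures and a topological $L^2$-signature theorem*, in High-Dimensional Manifold Topology, World Scientific, 2003.

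[Lü] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and K-Theory*, Springer, 2002.

[MS] M. Mihalik, S. Shepherd, *Splittings of one-ended groups with one-ended halfspaces*, arXiv:2308.06218.

[OS] B. Okun, K. Schreve, *The $L^2$-(co)homology of groups with hierarchies*, Algebr. Geom. Topol. 16 (2016).

[PT] J. Peterson, A. Thom, *Group cocycles and the ring of affiliated operators*, Invent. Math. 185 (2011).

[Sw] G. A. Swarup, *On the cut point conjecture*, Electron. Res. Announc. Amer. Math. Soc. 2 (1996).

[Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).

[WY] S. Wenger, R. Young, *Lipschitz homotopy groups of the Heisenberg groups*, Geom. Funct. Anal. 24 (2014).
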